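\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\calclayout
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\MA}{\mathsf{MA}}
\newcommand{\AM}{\mathsf{AM}}
\newcommand{\QMA}{\mathsf{QMA}}
\newcommand{\StoqMA}{\mathsf{StoqMA}}
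\newcommand{\Stoq}{\mathrm{Stoq}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\newcommand{\ipc}[2]{\left\langle #1,\,#2\right\rangle}

\begin{document}

\title[Certificates for stoquastic Hamiltonians]{Classical certificates for the ground state energy of stoquastic Hamiltonians via effective potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $k$-local Hamiltonians of bounded degree which are stoquastic, that is, whose off-diagonal entries are non-positive. We prove that approximating the ground state energy per term to any constant accuracy is a problem in $\NP$. Aharonov and Grilo obtained this for uniform, frustration-free Hamiltonians, and we remove both restrictions. Consequently, a PCP theorem for $\StoqMA$, in the form of hardness of this problem, holds if and only if $\StoqMA=\NP$. The proof uses the effective potential of localization landscape theory. We realize the qubits as wells of a Schr\"odinger operator on a torus of high dimension. We then show that this operator has a positive state of nearly minimal energy density whose logarithmic gradient is Lipschitz, with a constant independent of the dimension. The certificate is a polynomial approximation of the diffusion guided by that state. No assumption is made on the spectral gap or on the geometry of the interaction graph.
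\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec:intro}

Computing the ground state energy of a system of interacting spins is a basic task in condensed matter physics and in complexity theory. The system is described by a local Hamiltonian $H=H_1+\dots+H_m$, where each term has norm at most one and involves a bounded number of qubits. Kitaev \cite{KSV} proved that finding the lowest eigenvalue $E(H)$ to inverse polynomial accuracy is complete for $\QMA$, the quantum analogue of $\NP$. In physics one is often content with the energy density, which means an error $\eps m$ for a small constant $\eps$. For classical spins this weaker problem is still $\NP$-complete, by the PCP theorem \cite{ALMSS}. The quantum PCP conjecture asserts that for quantum spins it is still $\QMA$-complete, see \cite{AAV}. One would therefore like to know for which Hamiltonians a low energy density has a short classical proof. Such proofs exist for planar interaction graphs of bounded degree \cite{BaBT} and for two-body interactions on regular graphs of high degree \cite{BrH}, among other cases. The difficulty lies with sparse expanding graphs.

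A Hamiltonian is called \emph{stoquastic} if its off-diagonal entries in the computational basis are non-positive. These are the models without a sign problem, such as the Ising spin glass in a transverse field. Their complexity was first studied by Bravyi, DiVincenzo, Oliveira and Terhal \cite{BDOT}. At inverse polynomial accuracy the energy problem is complete for a class $\StoqMA$ satisfying $\NP\subset\MA\subset\StoqMA\subset\AM$, see \cite{BDOT,BBT,BH}. The frustration-free case is $\MA$-complete \cite{BT}, and the problem also falls into $\MA$ if the frustration is negligible \cite{AGL} or if a suitable guiding state exists \cite{Br}.

In 2019, Aharonov and Grilo \cite{AG} showed that at constant accuracy the randomness of the verifier can sometimes be removed. They considered stoquastic Hamiltonians of bounded degree that are \emph{uniform}: the ground space of each term is spanned by uniform superpositions over disjoint sets of strings. They proved that distinguishing the frustration-free ones from those with frustration at least $\eps m$ is in $\NP$. Their verifier searches a bounded neighborhood of a given string for a string forbidden by one of the terms. This relies on the fact that, without frustration, each term by itself dictates the ratios of the ground state amplitudes. In a frustrated model these ratios are unknown and may depend on the whole configuration. To the best of our knowledge, the general case has remained open, even for the transverse field Ising model and even with $\MA$ in place of $\NP$.

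Our approach comes from the localization landscape of Filoche and Mayboroda \cite{FM}. For a Schr\"odinger operator $S$ and the positive solution of $Su=1$, conjugation by $u$ turns the quadratic form of $S$ into a weighted Dirichlet form plus the \emph{effective potential} $Su/u=1/u$, see \cite{ADFJM}. Wang and Zhang \cite{WZ} established this identity for tight-binding Hamiltonians. They applied it to an eigenfunction times an exponential weight, and obtained Agmon estimates whose constants do not depend on the size of the system. Related estimates hold on Fock-space graphs \cite{BLG} and for general $M$-matrices \cite{FMT}. The lesson we take from \cite{WZ} is that a \emph{pointwise} bound on the effective potential controls the energy of every exponential tilt of a state. This is especially valuable for many particles, since there even a weak tilt can move the state to a different region of configuration space. We do not insist on the right-hand side $1$, and we choose the positive function $u$ to suit the problem.

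We now fix the notation for our main result. Let $k,D\in\N$. A \emph{$(k,D)$-stoquastic Hamiltonian} is an operator
\begin{equation}\label{eq:H}
H=\sum_{j=1}^mH_j\quad\text{on }\ell^2(\{0,1\}^n),\qquad H(x',x)\le0\quad\text{for all }x'\ne x,
\end{equation}
where each $H_j$ is a real symmetric matrix with $\|H_j\|\le1$, acting on a specified non-empty set $\supp H_j$ of at most $k$ qubits, and each qubit belongs to at least one and at most $D$ of these sets. For $\eps>0$, let $\Stoq(k,D,\eps)$ be the following promise problem. The input consists of such terms $H_1,\dots,H_m$, with rational entries, and a rational number $E_*$. The answer is yes if $E(H)\le E_*$, and no if $E(H)\ge E_*+\eps m$. All complexity classes below are classes of promise problems.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:main-intro}
For all $k,D\in\N$ and every $\eps>0$, the problem $\Stoq(k,D,\eps)$ belongs to $\NP$.
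\end{theorem}

\begin{remark}
The threshold $E_*$ is arbitrary, and only the sum $H$ has to be stoquastic. The theorem covers transverse field Ising models with couplings of either sign on any graph of bounded degree. After a sign change on one sublattice, similar to the one behind the dual landscape in \cite{WZ}, it also covers Heisenberg antiferromagnets on bipartite graphs of bounded degree. As in \cite{AG}, the bound on the degree is a hypothesis, and we do not treat unbounded degree. The verifier runs in polynomial time, with a very large exponent that depends on $k,D,\eps$.
\end{remark}

\begin{remark}
Under suitable circuit lower bounds one has $\AM=\NP$, see \cite{MV}, so the point of Theorem \ref{thm:main-intro} is that it is unconditional. Also, the witness cannot in general be a constant-depth circuit preparing a state of low energy. The code Hamiltonians of \cite{ABN} are stoquastic and have no such states.
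\end{remark}

Diagonal Hamiltonians are stoquastic. By the PCP theorem for formulas with boundedly many occurrences of each variable \cite{ALMSS,PY}, the problem $\Stoq(3,D,\eps)$ is therefore $\NP$-hard for some $D$ and $\eps$. This gives the following consequence, in which hardness refers to deterministic polynomial-time many-one reductions.

\begin{cor}\label{cor:pcp}
The problem $\Stoq(k,D,\eps)$ is $\NP$-complete for $k\ge3$, $D$ large enough and $\eps$ small enough. It is $\StoqMA$-hard for some $k,D,\eps$ if and only if $\StoqMA=\NP$. The same equivalence holds with $\MA$ or $\QMA$ in place of $\StoqMA$.
\end{cor}

The second result is the analytic core of the proof. Let $\T=\R/\Z$, let $U$ be a smooth real function on $\T^N$, and let $\lambda(U)$ be the lowest eigenvalue of $S=-\Delta+U$. We assume that, for some $K\ge1$,
\begin{equation}\label{eq:hess}
\|\nabla^2U(y)\|_{\rm op}\le K\qquad\text{for all }y\in\T^N.
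\end{equation}
For a Lipschitz function $g$ on $\T^N$, the energy of the positive state $e^g$ is
\begin{equation}\label{eq:energy}
\cE(g)=\frac{\int(|\nabla g|^2+U)\,e^{2g}\,dy}{\int e^{2g}\,dy}\ \ge\ \lambda(U).
\end{equation}

\begin{theorem}[Theorem \ref{thm:smooth}]\label{thm:smooth-intro}
Assume \eqref{eq:hess}. For every $0<s\le1$ there is $g\in C^1(\T^N)$ such that $\nabla g$ is $(K+2/s)$-Lipschitz in the Euclidean norm and
\[
\cE(g)\le\lambda(U)+9sK^2N .
\]
\end{theorem}

\begin{remark}
What matters is that the Lipschitz constant does not depend on $N$. One should not expect this of the true ground state. If it is a sum of two macroscopically different phases, its logarithm has a sharp crease where the two summands balance.
\end{remark}

Let us explain how the two theorems are related. The eigenvalue $\lambda(U)$ is the least average cost of steering a Brownian motion, when a drift $2v$ at the point $y$ costs $|v|^2+U(y)$. To accuracy $\eps N$, a time interval of bounded length and a single starting point suffice. The drift $2\nabla g$ is nearly optimal. We know no short description of $g$, but we do not need one. Since $\nabla g$ is Lipschitz, the drift along the trajectory is a Lipschitz function of the driving noise, and so it is close to a polynomial of bounded degree. This polynomial is the witness. Finally, a stoquastic Hamiltonian can be simulated by a Schr\"odinger operator satisfying \eqref{eq:hess}, with a small error in the energy density.

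Several of the tools are classical. The control formula for $\lambda(U)$ is due to Holland \cite{Ho}. Sup-convolution of subsolutions is standard in the theory of viscosity solutions \cite{CIL}. The regularization by a sup-convolution followed by an inf-convolution is that of Lasry and Lions \cite{LL}, and Bernard \cite{Be} used its analogue to construct $C^{1,1}$ subsolutions of first order equations. Differentiating an exponential integral along the Hamilton--Jacobi flow is the method of Bobkov, Gentil and Ledoux \cite{BGL}. The stability shared by Langevin dynamics and low degree polynomials was exploited for lower bounds in \cite{GJW}. Double wells were used to encode the transverse field Ising model in a Schr\"odinger operator in \cite{ZLLW}, and simulations with bounded couplings and extensive error go back to \cite{BDLT}. Our verifier calls the deterministic counting algorithm of De and Servedio \cite{DS}.

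In Section \ref{sec:pre} we collect the facts we need about effective potentials. Theorem \ref{thm:smooth-intro} is proved in Section \ref{sec:LL}, and the certificates are constructed in Section \ref{sec:cert}. Section \ref{sec:stoq} passes from qubits to the torus and completes the proof of Theorem \ref{thm:main-intro}.

\section{Certificates for the ground state energy of Schr\"odinger operators}\label{sec:schr}

\subsection{Preliminaries}\label{sec:pre}

Throughout Section \ref{sec:schr}, the potential $U$ satisfies \eqref{eq:hess}, and we write $S=-\Delta+U$ and $\lambda=\lambda(U)$. Functions on $\T^N$ are real valued and are identified with periodic functions on $\R^N$. The Euclidean norm is denoted by $|\cdot|$, and $\ipc{\phi}{S\phi}$ stands for the quadratic form $\int(|\nabla\phi|^2+U\phi^2)$.

The first lemma is the conjugation identity of \cite{ADFJM,WZ}, also known as the ground state representation, together with its version for subsolutions.

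\begin{lem}[Effective potential]\label{lem:eff}
Let $u>0$ and $F$ be Lipschitz functions on $\T^N$. If $u$ is smooth, then
\begin{equation}\label{eq:eff}
\ipc{uF}{S(uF)}=\int u^2|\nabla F|^2+\int\frac{Su}{u}\,u^2F^2 .
\end{equation}
If $Su\le\mu u$ in the sense of distributions for a constant $\mu$, then
\begin{equation}\label{eq:eff-sub}
\ipc{uF}{S(uF)}\le\int u^2|\nabla F|^2+\mu\int u^2F^2 .
\end{equation}
\end{lem}

\begin{proof}
Almost everywhere, $|\nabla(uF)|^2=u^2|\nabla F|^2+\nabla u\cdot\nabla(uF^2)$. Hence
\[
\ipc{uF}{S(uF)}=\int u^2|\nabla F|^2+\int\big(\nabla u\cdot\nabla(uF^2)+Uu\cdot uF^2\big).
\]
The last integral is $Su$ tested against $uF^2$. This is a non-negative Lipschitz function, and so an $H^1$ limit of non-negative smooth functions. Both claims follow.
\end{proof}

The operator $S$ has a smooth, strictly positive ground state $\psi=e^f$. Its effective potential is the constant $\lambda$, that is,
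\begin{equation}\label{eq:f}
\Delta f+|\nabla f|^2=U-\lambda .
\end{equation}

\begin{lem}\label{lem:grad}
For $1\le i\le N$ one has $|\partial_iU|\le K$ and $|\partial_if|\le K$. In particular,
\begin{equation}\label{eq:grad}
|\nabla U|\le K\sqrt N,\qquad|\nabla f|\le K\sqrt N,\qquad\max f-\min f\le KN .
\end{equation}
\end{lem}

\begin{proof}
Differentiating \eqref{eq:f} twice in $y_i$ gives
\[
\Delta\partial_i^2f+2\nabla f\cdot\nabla\partial_i^2f+2|\nabla\partial_if|^2=\partial_i^2U\le K .
\]
At a minimum point of $\partial_i^2f$ the first term is non-negative and the second vanishes, so $2(\partial_i^2f)^2\le K$ there. Thus $\partial_i^2f\ge-\sqrt{K/2}\ge-K$ everywhere. We also have $\partial_i^2U\ge-K$.

Now let $\gamma$ be a smooth $1$-periodic function of one variable with $\gamma''\ge-K$. Its derivative vanishes at some $t_0$ and at $t_0+1$. Integrating $\gamma''$ over $[t_0,t]$ and over $[t,t_0+1]$ gives $-K\le\gamma'(t)\le K$. Apply this to $U$ and $f$ along coordinate lines.
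\end{proof}

\subsection{Landscape theory in high dimensions}\label{sec:LL}

For a Lipschitz function $\phi$ on $\T^N$ and $t>0$, define
\begin{equation}\label{eq:Q}
\begin{aligned}
Q_t\phi(y)&=\max_{p\in\R^N}\Big\{\phi(y+p)-\frac{|p|^2}{4t}\Big\},\\
Q_{-t}\phi(y)&=\min_{p\in\R^N}\Big\{\phi(y+p)+\frac{|p|^2}{4t}\Big\},
\end{aligned}
\end{equation}
and let $Q_0\phi=\phi$. If $\phi$ is $K$-Lipschitz in each coordinate, then so is $Q_t\phi$ for every $t\in\R$. By the Hopf--Lax formula \cite[Section 3.3]{Ev}, the function $(t,y)\mapsto Q_t\phi(y)$ is Lipschitz on $\R\times\T^N$ and satisfies
\begin{equation}\label{eq:HJ}
\partial_tQ_t\phi=|\nabla Q_t\phi|^2\qquad\text{almost everywhere.}
\end{equation}
The precise form of Theorem \ref{thm:smooth-intro} is as follows.

\begin{theorem}\label{thm:smooth}
Let $0<s\le1$. There is $t\in[s/4,3s/4]$ such that the function
\[
g=Q_{t-s}Q_sf+tU
\]
is of class $C^1$ and satisfies, for all $i$ and all $y,y'\in\R^N$,
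\begin{equation}\label{eq:smooth}
|\partial_ig|\le2K,\qquad|\nabla g(y)-\nabla g(y')|\le\Big(K+\frac2s\Big)|y-y'|,
\end{equation}
as well as $\cE(g)\le\lambda+9sK^2N$.
\end{theorem}

\begin{remark}
The forward flow nearly preserves the upper bound on the effective potential, but it does not remove creases. The backward flow removes the creases, but gives no such pointwise bound. We will transfer the energy estimate from one flow to the other by comparing the $L^2$ norms at their endpoints.
\end{remark}

The proof rests on two lemmas. In the first one, the role of the landscape is played by an envelope of translates of the ground state.

\begin{lem}\label{lem:envelope}
For $0\le t\le1$, the function $u_t=e^{Q_tf}$ satisfies
\begin{equation}\label{eq:sub}
Su_t\le(\lambda+2tK^2N)\,u_t
\end{equation}
in the sense of distributions. As a consequence,
\begin{equation}\label{eq:forward}
\cE(Q_tf+tU)\le\lambda+3tK^2N .
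\end{equation}
\end{lem}

\begin{proof}
We may assume $t>0$. A maximizer in \eqref{eq:Q} satisfies $p=2t\nabla f(y+p)$, so $|p|\le2tK\sqrt N$ by \eqref{eq:grad}. Therefore
\[
u_t=\max_{|p|\le2tK\sqrt N}\psi_p,\qquad\psi_p(y)=e^{-|p|^2/4t}\,\psi(y+p).
\]
For these $p$, the effective potential of $\psi_p$ is
\[
\frac{S\psi_p}{\psi_p}(y)=\lambda+U(y)-U(y+p)\le\lambda+2tK^2N .
\]
The maximum of finitely many weak subsolutions of a linear elliptic equation is a weak subsolution. Since $p$ ranges over a compact set, $u_t$ is a uniform limit of such finite maxima. This proves \eqref{eq:sub}.

Now apply \eqref{eq:eff-sub} with $u=u_t$ and $F=e^{tU}$. We have $|\nabla F|^2\le t^2K^2NF^2\le tK^2NF^2$, and \eqref{eq:forward} follows.
\end{proof}

The second lemma identifies the energy with the growth rate of
\[
\Phi(g)=\frac12\ln\int e^{2g}\,dy .
\]
Note that $\Phi$ is monotone: $g\le g'$ implies $\Phi(g)\le\Phi(g')$.

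\begin{lem}\label{lem:norm}
Let $0<s\le1$. Suppose $h_t(y)$ is Lipschitz on $[0,s]\times\T^N$, with $\partial_th_t=|\nabla h_t|^2$ and $|\nabla h_t|\le K\sqrt N$ almost everywhere. Then
\begin{equation}\label{eq:norm}
\Big|\Phi(h_s+sU)-\Phi(h_0)-\int_0^s\cE(h_t+tU)\,dt\Big|\le\frac32s^2K^2N .
\end{equation}
\end{lem}

\begin{proof}
Put $g_t=h_t+tU$. The function $t\mapsto\Phi(g_t)$ is Lipschitz, and for almost every $t$,
\[
\frac{d}{dt}\Phi(g_t)=\frac{\int(|\nabla h_t|^2+U)\,e^{2g_t}}{\int e^{2g_t}} .
\]
By \eqref{eq:grad}, $|\nabla g_t|^2$ and $|\nabla h_t|^2$ differ by at most $(2t+t^2)K^2N\le3tK^2N$. So the derivative differs from $\cE(g_t)$ by at most $3tK^2N$, and it remains to integrate over $[0,s]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Lemma \ref{lem:norm} for the family $Q_tf$, combined with \eqref{eq:forward}, gives
\begin{equation}\label{eq:growth}
\Phi(Q_sf+sU)-\Phi(f)\le s\lambda+3s^2K^2N .
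\end{equation}
Next let $h_t=Q_{t-s}Q_sf$ for $0\le t\le s$. By \eqref{eq:HJ} with $\phi=Q_sf$, this family also satisfies the hypotheses of Lemma \ref{lem:norm}. Its endpoints obey
\[
h_s=Q_sf,\qquad h_0\ge f,
\]
the latter because $Q_sf(y+p)\ge f(y)-|p|^2/4s$ for every $p$. By Lemma \ref{lem:norm}, the monotonicity of $\Phi$, and \eqref{eq:growth},
\[
\int_0^s\big(\cE(h_t+tU)-\lambda\big)\,dt\le\frac92s^2K^2N .
\]
The integrand is non-negative by \eqref{eq:energy}. Hence there is $t\in[s/4,3s/4]$ with $\cE(h_t+tU)\le\lambda+9sK^2N$.

It remains to check \eqref{eq:smooth}, for which we recall the argument of \cite{LL}. The function $h_t(y)-|y|^2/(4(s-t))$ is an infimum of affine functions of $y$, so it is concave. Similarly, $G(x)=Q_sf(x)+|x|^2/4s$ is convex. Moreover,
\[
h_t(y)+\frac{|y|^2}{4t}=\min_{x\in\R^N}\Big\{G(x)+\Big[\frac{|x-y|^2}{4(s-t)}+\frac{|y|^2}{4t}-\frac{|x|^2}{4s}\Big]\Big\}.
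\]
The quadratic form in square brackets is non-negative by the Cauchy--Schwarz inequality, so it is convex in $(x,y)$. Minimizing a jointly convex function over $x$ leaves a convex function of $y$. We conclude that, as distributions,
\[
-\frac2s\le-\frac1{2t}\le\nabla^2h_t\le\frac1{2(s-t)}\le\frac2s .
\]
Thus $h_t\in C^1$ and $\nabla h_t$ is $(2/s)$-Lipschitz. Also $|\partial_ih_t|\le K$. Adding $tU$ gives \eqref{eq:smooth}.
\end{proof}

\subsection{Polynomial certificates}\label{sec:cert}

Fix positive integers $\beta,\sigma,r$, and put
\[
\tau=\frac1{2\sigma^2},\qquad J=\frac\beta\tau .
\]
Here $\beta$ is the time horizon, $\tau$ is the time step, and $J$ is the number of steps. Note that $\sqrt{2\tau}=1/\sigma$ is rational. Let $\xi_1,\dots,\xi_J$ be independent standard Gaussian vectors in $\R^N$. For a random vector or scalar $X$, write $\|X\|_2=(\Ex|X|^2)^{1/2}$.

A \emph{certificate} consists of a point $y_0\in[0,1]^N$ and maps $v_0,\dots,v_{J-1}$ with values in $\R^N$, such that each coordinate $v_{j,i}$ is a polynomial of degree at most $r$ in the entries of $\xi_1,\dots,\xi_j$, and
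\begin{equation}\label{eq:adm}
\|v_{j,i}\|_2\le3K .
\end{equation}
In particular, $v_0$ is constant. The trajectory and the cost of the certificate are defined by
\begin{gather}
Y_0=y_0,\qquad Y_{j+1}=Y_j+2\tau v_j+\sqrt{2\tau}\,\xi_{j+1},\label{eq:traj}\\
\cC=\frac1J\sum_{j=0}^{J-1}\Ex\big(|v_j|^2+U(Y_j)\big).\label{eq:cost}
\end{gather}
The certificate is called \emph{rational} if $y_0$ and all the coefficients are rational.

\begin{theorem}\label{thm:cert}
For every $K\ge1$ and $0<\eps\le1$ there are $\beta,\sigma,r$ such that the following holds for all $N$ and all smooth $U$ satisfying \eqref{eq:hess}.
\begin{enumerate}
\item[(i)] Every certificate has cost $\cC\ge\lambda(U)-\eps N$.
\item[(ii)] Some rational certificate has cost $\cC\le\lambda(U)+\eps N$. Its bit length is bounded by a polynomial in $N$ that depends only on $K$ and $\eps$.
\end{enumerate}
\end{theorem}

\begin{proof}
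Let $\beta=\lceil2K/\eps\rceil$. We will choose $\sigma$ large and then $r$ large, depending only on $K$ and $\eps$. We realize the noise as $\xi_{j+1}=(B_{(j+1)\tau}-B_{j\tau})/\sqrt\tau$, where $B$ is a standard Brownian motion in $\R^N$.

\smallskip
\noindent{\bf Step I: the lower bound.}
Given a certificate, set $v(t)=v_j$ for $j\tau\le t<(j+1)\tau$, and
\[
Y(t)=y_0+2\int_0^tv(t')\,dt'+\sqrt2\,B_t .
\]
The process $v$ is adapted and square integrable, and $Y(j\tau)=Y_j$. By It\^o's formula and \eqref{eq:f},
\begin{align*}
\Ex f(Y(\beta))-f(y_0)&=\Ex\int_0^\beta\big(\Delta f+2v\cdot\nabla f\big)\,dt\\
&=\Ex\int_0^\beta\big(U-\lambda+|v|^2-|v-\nabla f|^2\big)\,dt,
\end{align*}
where $U$ and the derivatives of $f$ are evaluated at $Y(t)$. The left side is at least $-KN$ by \eqref{eq:grad}. For $j\tau\le t\le(j+1)\tau$, the bound \eqref{eq:adm} gives $\|Y(t)-Y_j\|_2\le(6K\tau+\sqrt{2\tau})\sqrt N$. Since $U$ is $K\sqrt N$-Lipschitz, division by $\beta$ yields
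\[
\lambda\le\cC+\Big(\frac K\beta+6K^2\tau+K\sqrt{2\tau}\Big)N .
\]
This proves (i) for all large $\sigma$ and all $r$.

\smallskip
\noindent{\bf Step II: a Lipschitz drift.}
Take $g$ from Theorem \ref{thm:smooth} with $s=\eps/(36K^2)$, and put $L=K+2/s$. Then $\cE(g)\le\lambda+\eps N/4$. The function $P=|\nabla g|^2+U$ is Lipschitz with constant $(4L+1)K\sqrt N$. Consider the diffusion
\[
dZ_t=2\nabla g(Z_t)\,dt+\sqrt2\,dB_t .
\]
Modulo $\Z^N$, it leaves invariant the probability measure proportional to $e^{2g}dy$. If $Z_0$ has this law, then $\Ex P(Z_t)=\cE(g)$ for all $t$. Hence there is a deterministic starting point $Z_0=y_0\in[0,1]^N$ for which
\begin{equation}\label{eq:start}
\frac1J\sum_{j=0}^{J-1}\Ex P(Z_{j\tau})\le\lambda+\frac{\eps N}4 .
\end{equation}
Let $\wt Y_j$ be the Euler scheme for this diffusion:
\[
\wt Y_0=y_0,\qquad\wt v_j=\nabla g(\wt Y_j),\qquad\wt Y_{j+1}=\wt Y_j+2\tau\wt v_j+\sqrt{2\tau}\,\xi_{j+1}.
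\]
Put $\alpha=(4K\tau+\sqrt{2\tau})\sqrt N$, so that $\|Z_t-Z_{j\tau}\|_2\le\alpha$ for $j\tau\le t\le(j+1)\tau$. The errors $d_j=\|Z_{j\tau}-\wt Y_j\|_2$ satisfy
\[
d_0=0,\qquad d_{j+1}\le(1+2L\tau)d_j+2L\tau\alpha ,
\]
and therefore $d_j\le e^{2L\beta}\alpha$. We now fix $\sigma$ so large that (i) holds and
\[
(4L+1)Ke^{2L\beta}(4K\tau+\sqrt{2\tau})\le\eps/4 .
\]
Then \eqref{eq:start} gives
\begin{equation}\label{eq:euler}
\frac1J\sum_{j=0}^{J-1}\Ex\big(|\wt v_j|^2+U(\wt Y_j)\big)\le\lambda+\frac{\eps N}2 .
\end{equation}

\smallskip
\noindent{\bf Step III: truncation of the Hermite expansion.}
For two noise sequences $\xi$ and $\xi'$, induction on $j$ shows that
\[
|\wt Y_j(\xi)-\wt Y_j(\xi')|\le e^{2L\beta}\sqrt{2\tau}\sum_{l\le j}|\xi_l-\xi'_l|\le e^{2L\beta}\sqrt{2\beta}\,|\xi-\xi'| .
\]
So $\wt v_j:\R^{jN}\to\R^N$ is Lipschitz with constant $\Lambda=Le^{2L\beta}\sqrt{2\beta}$. Let $\wt v_j^{(l)}$ be its component of degree $l$ in the Hermite expansion. Each of the $N$ coordinates of $\wt v_j$ has gradient of length at most $\Lambda$, and hence
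\[
\sum_{l\ge0}l\,\|\wt v_j^{(l)}\|_2^2=\sum_{i=1}^N\Ex|\nabla_\xi\wt v_{j,i}|^2\le\Lambda^2N .
\]
Define $v_j=\sum_{l\le r}\wt v_j^{(l)}$, which is a polynomial in $\xi_1,\dots,\xi_j$. It satisfies
\[
\|v_{j,i}\|_2\le\|\wt v_{j,i}\|_2\le2K,\qquad\|v_j-\wt v_j\|_2\le\Lambda\sqrt{N/r}.
\]
Thus $(y_0,v_0,\dots,v_{J-1})$ is a certificate. Its trajectory obeys
\[
\|Y_j-\wt Y_j\|_2=2\tau\Big\|\sum_{l<j}(v_l-\wt v_l)\Big\|_2\le2\beta\Lambda\sqrt{N/r}.
\]
Consequently, its cost exceeds the left side of \eqref{eq:euler} by at most $2K\beta\Lambda N/\sqrt r$. We fix $r$ so that this is at most $\eps N/4$.

\smallskip
\noindent{\bf Step IV: rounding.}
Expand each $v_{j,i}$ in products of monic Hermite polynomials. There are at most $(JN+1)^r$ such products of degree at most $r$. They are orthogonal, have integer coefficients, and have squared norms between $1$ and $r!$. In particular, the coefficients of $v_{j,i}$ in this basis are at most $2K$ in absolute value.

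Let $0<\gamma\le1$. Rounding these coefficients and $y_0$ to $O(\ln(N+1))$ binary digits, with an implied constant depending on $\gamma,J,r$, we can ensure that each $v_{j,i}$ moves by at most $\gamma$ in $L^2$ and each coordinate of $y_0$ by at most $\gamma$. Then \eqref{eq:adm} still holds, and the cost changes by at most $(5+1+2\beta)K\gamma N$. For small $\gamma$ this is at most $\eps N/4$, which proves (ii).
\end{proof}

To evaluate the cost without random bits, we use the following result of De and Servedio \cite{DS}. It also follows by enumerating the seeds of Kane's pseudorandom generator \cite{Ka}.

\begin{theorem}[\cite{DS,Ka}]\label{thm:DS}
Fix $r\in\N$ and $\gamma>0$. There is a deterministic polynomial-time algorithm which, given a polynomial $p$ of degree at most $r$ with rational coefficients in any number of variables, computes $\Prob(p(\xi)\ge0)$ to within $\gamma$. Here $\xi$ is a standard Gaussian vector.
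\end{theorem}

We say that $U$ is \emph{$K$-simple} if it satisfies \eqref{eq:hess} and is given as a sum of at most $KN$ terms of the form $A\cos(2\pi\omega\cdot y)$ or $A\sin(2\pi\omega\cdot y)$, where $A$ is rational, $|A|\le K$, and $\omega\in\Z^N$ satisfies $\sum_i|\omega_i|\le K$.

\begin{lem}\label{lem:verify}
Fix $K,\beta,\sigma,r\in\N$ and $\eps>0$. Given a $K$-simple potential $U$ and rational data $(y_0,v_0,\dots,v_{J-1})$, one can check in deterministic polynomial time whether the data form a certificate and, if they do, compute its cost to within $\eps N$.
\end{lem}

\begin{proof}
The numbers $\Ex v_{j,i}^2$ are computed exactly from the Gaussian moments. This checks \eqref{eq:adm} and gives the first part of \eqref{eq:cost}.

For the second part it is enough to compute $\Ex\cos(2\pi p)$ and $\Ex\sin(2\pi p)$ to within $\eps/K^2$, where $p=\omega\cdot Y_j$ and $\omega$ is a frequency of $U$. By \eqref{eq:traj} and \eqref{eq:adm}, $p$ is an explicit rational polynomial of degree at most $r$, and
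\[
\|p\|_2\le K\big(1+6K\beta+\sqrt{2\beta}\big).
\]
This bound does not depend on $N$. Let $T$ be a large integer, and split $[-T,T)$ into $2T^2$ half-open intervals of length $1/T$. Replace $\cos(2\pi\,\cdot)$ by a rational step function that is constant on each interval and vanishes outside $[-T,T)$. By Chebyshev's inequality, this can be done so that the expectation changes by $O(1/T)$. The probability of each interval is a difference of two probabilities of the form $\Prob(p-c\ge0)$. We compute these by Theorem \ref{thm:DS} with $\gamma=T^{-3}$, which adds another error $O(1/T)$. The sine is treated in the same way. A sufficiently large constant $T$ gives the required accuracy.
\end{proof}

\section{Stoquastic Hamiltonians}\label{sec:stoq}

In this section we transfer the certificates from the torus to qubits by means of the following simulation.

\begin{theorem}\label{thm:sim}
For all $k,D\in\N$ and $\eps>0$ there are $K,M\in\N$ and a deterministic polynomial-time algorithm with the following property. Given a $(k,D)$-stoquastic Hamiltonian $H$ with $m$ rational terms, it produces a $K$-simple potential $U$ on $\T^N$, with $N\le2^km$, such that
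\begin{equation}\label{eq:sim}
|M\lambda(U)-E(H)|\le\eps N .
\end{equation}
\end{theorem}

The proof has two parts. We first arrange that every off-diagonal term flips a single bit. We then replace each bit by a circle on which a landscape has two wells.

\subsection{Reduction to single spin flips}\label{sec:flip}

Let $\cA$ be the family of all non-empty sets of qubits contained in some $\supp H_j$, and let $N=|\cA|\le2^km$. For distinct $a,b\in\cA$, write $a\sim b$ if some $\supp H_j$ meets both $a$ and $b$. This defines a graph on $\cA$ whose degree is bounded in terms of $k$ and $D$.

Let $1_a\in\{0,1\}^n$ be the indicator of $a$, and let $\oplus$ denote addition modulo $2$. Put
\[
c_a^0(x)=-H(x\oplus1_a,x),\qquad V_a^0(x)=\sum_{j:\,\supp H_j=a}H_j(x,x)-c_a^0(x).
\]
Only the terms with $a\subset\supp H_j$ contribute to $c_a^0$. Thus $0\le c_a^0\le D$ and $|V_a^0|\le2D$, and
\[
(H\phi)(x)=\sum_{a\in\cA}\Big[c_a^0(x)\big(\phi(x)-\phi(x\oplus1_a)\big)+V_a^0(x)\phi(x)\Big].
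\]
We now give every flip pattern its own bit. For $z\in\{0,1\}^{\cA}$, let $x(z)=\bigoplus_az_a1_a$, and let $z^a$ be $z$ with the bit $a$ reversed. Define an operator on $\ell^2(\{0,1\}^\cA)$ by
\[
(\wt H\phi)(z)=\sum_{a\in\cA}\Big[c_a^0(x(z))\big(\phi(z)-\phi(z^a)\big)+V_a^0(x(z))\phi(z)\Big].
\]
The coefficients with index $a$ depend only on $z_a$ and on the bits $z_b$ with $b\sim a$. Since $H$ is symmetric, $c_a^0(x\oplus1_a)=c_a^0(x)$. So $c_a^0(x(z))$ does not depend on $z_a$, and $\wt H$ is symmetric.

\begin{lem}\label{lem:lift}
$E(\wt H)=E(H)$.
\end{lem}

\begin{proof}
The linear map $z\mapsto x(z)$ is onto, because $\cA$ contains all singletons. We have $\wt H(\phi\circ x)=(H\phi)\circ x$. Hence every eigenvalue of $H$ is an eigenvalue of $\wt H$.

Conversely, the off-diagonal entries of $\wt H$ are non-positive, so it has a non-negative ground state. Translations by elements of the kernel of $z\mapsto x(z)$ commute with $\wt H$. Averaging the ground state over these translations gives a non-zero ground state of the form $\phi\circ x$. Then $H\phi=E(\wt H)\phi$.
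\end{proof}

Let $\eta$ be the reciprocal of a positive integer, and round the coefficients:
\[
c_a(z)=\eta\big\lfloor c_a^0(x(z))/\eta\big\rfloor+\eta,\qquad V_a(z)=\eta\big\lfloor V_a^0(x(z))/\eta\big\rfloor .
\]
Let $H^\eta$ be the operator obtained from $\wt H$ by using these coefficients. Its quadratic form is
\begin{equation}\label{eq:Heta}
\ipc{\phi}{H^\eta\phi}=\sum_{a\in\cA}\sum_z\Big[\frac12c_a(z)\big(\phi(z)-\phi(z^a)\big)^2+V_a(z)\phi(z)^2\Big].
\end{equation}
Since $\|H^\eta-\wt H\|\le3\eta N$, Lemma \ref{lem:lift} gives
\begin{equation}\label{eq:round}
|E(H^\eta)-E(H)|\le3\eta N .
\end{equation}
Fix $q=q(k,D)\in\N$ such that the graph on $\cA$ has degree at most $q$, and
\[
\eta\le c_a\le q,\qquad|V_a|\le q .
\]

\subsection{Qubits as wells of a landscape}\label{sec:wells}

Let $M\ge16$ be an integer and $\delta=1/M$. Let $\cN\subset\T$ be the open $\delta$-neighborhood of $\{0,1/2\}$. We call its two components the \emph{necks}. Its complement consists of the two \emph{wells} $I_1=[\delta,1/2-\delta]$ and $I_0=I_1+1/2$. We fix three smooth functions on $\T$:
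\begin{itemize}
\item $w\ge0$ has period $1/2$, is supported in $\cN$, and has integral $1$ over each neck;
\item $\theta$ equals $1$ on $I_1$ and $0$ on $I_0$, with $\theta'=w$ on the neck at $0$ and $\theta'=-w$ on the neck at $1/2$, so that $\theta(\cdot+1/2)=1-\theta$;
\item $\chi$ takes values in $[0,1]$, equals $1$ on $\cN$, and has support of length at most $8\delta$.
\end{itemize}
For $y\in\T^\cA=\T^N$, let $y^a$ be $y$ with $1/2$ added to the coordinate $a$, and write $F^a(y)=F(y^a)$. The functions
\[
\Theta_z(y)=\prod_{a:\,z_a=1}\theta(y_a)\prod_{a:\,z_a=0}\big(1-\theta(y_a)\big)
\]
form a partition of unity, and $\Theta_z(y^a)=\Theta_{z^a}(y)$. We extend the coefficients to the torus by
\[
c_a(y)=\sum_zc_a(z)\Theta_z(y),\qquad V_a(y)=\sum_zV_a(z)\Theta_z(y).
\]
The extensions satisfy the same bounds and depend on the same coordinates as before. In particular, $c_a(y)$ does not depend on $y_a$.

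The landscape is $u=\sqrt\rho$, where
\begin{equation}\label{eq:rho}
\rho(y)=\prod_{a\in\cA}\rho_{c_a(y)}(y_a),\qquad\rho_c=\Big(1+\frac{4Mw}{c}\Big)^{-1}.
\end{equation}
Thus $\rho_c=1$ in the wells, and the depth of the necks encodes the flip rate $c$. We choose the potential so that $u$ has a prescribed effective potential:
\begin{equation}\label{eq:U0}
U_0=\frac{\Delta u}{u}+\frac WM,\qquad W(y)=\sum_{a\in\cA}\big[V_a(y)+3q(q+1)\chi(y_a)\big].
\end{equation}
Indeed, $(-\Delta+U_0)u/u=W/M$. By the identity \eqref{eq:eff},
\begin{equation}\label{eq:form}
M\lambda(U_0)=\min_{\int F^2\rho=1}\cQ(F),\qquad\cQ(F)=\int\big(M|\nabla F|^2+WF^2\big)\rho\,dy,
\end{equation}
where the minimum is over smooth $F$.

\begin{lem}\label{lem:wells}
There is a constant $C$, depending only on $q$ and $\eta$, such that
\[
|M\lambda(U_0)-E(H^\eta)|\le C\delta N .
\]
\end{lem}

\begin{proof}
Below, $C$ may change from line to line, but it depends only on $q$ and $\eta$. An \emph{$a$-line} is a circle $\ell\subset\T^\cA$ on which all coordinates other than $y_a$ are fixed. On such a line $c=c_a(y)$ is constant, and
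\[
\rho=\rho_c(y_a)\,\hat\rho ,
\]
where $\hat\rho$ is the product of the other factors in \eqref{eq:rho}. Only the factors with $b\sim a$ depend on $y_a$, and they do so through $c_b\in[\eta,q]$. Hence
\begin{equation}\label{eq:hatrho}
\max_\ell\hat\rho\le(q/\eta)^q\min_\ell\hat\rho .
\end{equation}
We call the $a$-line \emph{good} if $y_b\notin\cN$ for all $b\sim a$. On a good line the factors with $b\sim a$ equal $1$, so $\hat\rho$ is constant. Let
\[
G_a=\{y:\ y_a\notin\cN\text{ and }y_b\notin\cN\text{ for all }b\sim a\}.
\]
The shift $y\mapsto y^a$ maps $G_a$ onto itself and preserves $\rho$ there. Finally, define $z(y)\in\{0,1\}^\cA$ by letting $z_a(y)=1$ if $y_a\in[0,1/2)$, and $z_a(y)=0$ otherwise. For $y\in G_a$, we have $c_a(y)=c_a(z(y))$ and $V_a(y)=V_a(z(y))$.

\smallskip
\noindent{\bf Part I: the lower bound.}
Let $F$ be smooth, and suppose $d\mu=F^2\rho\,dy$ is a probability measure. Define
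\[
p(z)=\mu\{y:z(y)=z\},\qquad p_a(z)=\mu\{y\in G_a:z(y)=z\}.
\]
We use the unit vector $\sqrt p$ as a trial state in \eqref{eq:Heta}. Since $p_a\le p$, expanding the squares gives
\[
\big(\sqrt{p(z)}-\sqrt{p(z^a)}\big)^2\le\big(\sqrt{p_a(z)}-\sqrt{p_a(z^a)}\big)^2+(p-p_a)(z)+(p-p_a)(z^a).
\]
The numbers $\sqrt{p_a(z)}$ and $\sqrt{p_a(z^a)}$ are the $L^2(\rho)$ norms of $F$ and $F^a$ on the set $\{y\in G_a:z(y)=z\}$. By the triangle inequality,
\begin{equation}\label{eq:low1}
\frac12\sum_zc_a(z)\big(\sqrt{p(z)}-\sqrt{p(z^a)}\big)^2\le R_a+q\,\mu(G_a^c),
\end{equation}
where
\[
R_a=\frac12\int_{G_a}c_a(F-F^a)^2\rho\ \le\ 2q .
\]

Consider a good $a$-line $\ell$. A maximum point and a minimum point of $F|_\ell$ cut $\ell$ into two arcs. Let $r_1$ and $r_2$ be the integrals of $1/\rho_c$ over these arcs, so that $r_1+r_2=1+8M/c$. The Cauchy--Schwarz inequality on each arc, together with $1/r_1+1/r_2\ge4/(r_1+r_2)$, gives
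\[
M\int_\ell|\partial_aF|^2\rho_c\,dy_a\ge\frac{4M(\osc_\ell F)^2}{1+8M/c}\ge\frac{1}{1+q\delta/8}\cdot\frac c2\,(\osc_\ell F)^2 .
\]
On $\ell$ we have $|F-F^a|\le\osc_\ell F$. Multiplying by the constant $\hat\rho$ and integrating over all good lines, we obtain
\begin{equation}\label{eq:low2}
M\int|\partial_aF|^2\rho\ge\frac{R_a}{1+q\delta/8}\ge R_a-q^2\delta .
\end{equation}
For the potential,
\begin{equation}\label{eq:low3}
\sum_zV_a(z)p(z)\le\int V_a\,d\mu+2q\,\mu(G_a^c).
\end{equation}
Moreover, $\sum_a\mu(G_a^c)\le(q+1)\sum_a\int\chi(y_a)\,d\mu$. So the errors $3q\sum_a\mu(G_a^c)$ in \eqref{eq:low1} and \eqref{eq:low3} are paid for by the terms of $W$ containing $\chi$. Summing \eqref{eq:low1}--\eqref{eq:low3} over $a$, we conclude that
\[
E(H^\eta)\le\ipc{\sqrt p}{H^\eta\sqrt p}\le\cQ(F)+q^2\delta N .
\]

\smallskip
\noindent{\bf Part II: the upper bound.}
Let $\phi\ge0$ be a ground state of $H^\eta$, and put $F=\sum_z\phi(z)\Theta_z$. We normalize $\phi$ so that $d\mu=F^2\rho\,dy$ is a probability measure. Multiplying the eigenvalue equation by $\Theta_z(y)$ and summing over $z$ gives the pointwise identity
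\begin{equation}\label{eq:T}
E(H^\eta)F=\sum_aT_a,
\end{equation}
where
\[
T_a=\sum_z\Theta_z\Big[c_a(z)\big(\phi(z)-\phi(z^a)\big)+V_a(z)\phi(z)\Big].
\]
Since $F^a=\sum_z\phi(z^a)\Theta_z$ and $\phi\ge0$,
\begin{equation}\label{eq:T2}
\begin{aligned}
T_a&=c_a(F-F^a)+V_aF&&\text{on }G_a,\\
|T_a|&\le2q(F+F^a)&&\text{everywhere.}
\end{aligned}
\end{equation}

On an $a$-line $\ell$ we have $F=F_0+(F_1-F_0)\theta(y_a)$, with constants $F_0,F_1\ge0$. Because $|\theta'|=w$ and $w\rho_c\le c/4M$,
\begin{equation}\label{eq:up1}
M\int_\ell|\partial_aF|^2\rho_c\,dy_a\le\frac c4(F_1-F_0)^2\int_\T w=\frac c2(F_1-F_0)^2 .
\end{equation}
Each well has length at least $1/4$, so $\int_\ell F^2\rho\ge\frac14(F_0^2+F_1^2)\min_\ell\hat\rho$. Together with \eqref{eq:hatrho}, \eqref{eq:up1} and $\rho_c\le1$, this shows that on every $a$-line,
\begin{equation}\label{eq:up2}
\max_\ell\big[(F^2+(F^a)^2)\rho\big]+M\int_\ell|\partial_aF|^2\rho\le C\int_\ell F^2\rho .
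\end{equation}

We draw three consequences from \eqref{eq:up2}. First, integrating along $b$-lines gives
\begin{equation}\label{eq:up3}
\mu\{y_b\in\cN\}\le\int\chi(y_b)\,d\mu\le C\delta\qquad\text{for every }b\in\cA .
\end{equation}
Second, the union of the $a$-lines that are not good has $\mu$-measure at most $C\delta$ by \eqref{eq:up3}. By \eqref{eq:up2}, these lines contribute at most $C\delta$ to each of $M\int|\partial_aF|^2\rho$ and $\int(F^2+(F^a)^2)\rho$. Third, the set $\{y_a\in\cN\}$ also contributes at most $C\delta$ to the latter integral. Hence
\begin{equation}\label{eq:up4}
\int_{G_a^c}\big(F^2+(F^a)^2\big)\rho\le C\delta .
\end{equation}

On a good $a$-line,
\[
\int_{\ell\cap G_a}c_aF(F-F^a)\rho=\Big(\frac12-2\delta\Big)c\,(F_1-F_0)^2\hat\rho .
\]
This differs from $\hat\rho$ times the right side of \eqref{eq:up1} by at most $C\delta\int_\ell F^2\rho$. Adding the contributions of all $a$-lines, we get
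\[
M\int|\partial_aF|^2\rho\le\int_{G_a}c_aF(F-F^a)\rho+C\delta .
\]
With \eqref{eq:T2}, \eqref{eq:up3} and \eqref{eq:up4}, this gives
\[
\int\Big(M|\partial_aF|^2+\big[V_a+3q(q+1)\chi(y_a)\big]F^2\Big)\rho\le\int FT_a\,\rho+C\delta .
\]
Summing over $a$ and using \eqref{eq:T}, we obtain $\cQ(F)\le E(H^\eta)+C\delta N$. In view of \eqref{eq:form}, the two parts prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sim}]
Choose $\eta\le\eps/9$, and then $M$ so large that $C\delta\le\eps/3$ in Lemma \ref{lem:wells}. By \eqref{eq:round},
\[
|M\lambda(U_0)-E(H)|\le2\eps N/3 .
\]
The potential \eqref{eq:U0} is the sum over $a\in\cA$ of the smooth functions
\[
\partial_a^2\ln u+(\partial_a\ln u)^2+\frac{V_a+3q(q+1)\chi(y_a)}M .
\]
The function with index $a$ involves only the coordinates within graph distance two of $a$. It is determined by the graph on those coordinates and by the tables of values of $V_a$, $c_a$ and $c_b$ for $b\sim a$. These values are multiples of $\eta$ in $[-q,q]$. Up to a relabeling of the variables, the function therefore belongs to a finite list that depends only on $k,D,\eps$.

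For each function on the list, fix once and for all a trigonometric polynomial with rational coefficients, in the same variables, that approximates it uniformly to within $\eps/(3M)$. This finite table is part of the algorithm. Let $U$ be the sum of the corresponding $N$ trigonometric polynomials. It is computed from $H$ in polynomial time, and $M|\lambda(U)-\lambda(U_0)|\le\eps N/3$. This proves \eqref{eq:sim}.

Each variable occurs in a bounded number of the summands, and each summand has a bounded number of variables. So $\nabla^2U$ is a symmetric matrix with bounded entries and boundedly many non-zero entries in each row, and its operator norm is bounded. All these bounds depend only on $k,D,\eps$. Hence $U$ is $K$-simple for some integer $K=K(k,D,\eps)$.
\end{proof}

\subsection{The verifier}\label{sec:verifier}

We can now state and prove the precise form of Theorem \ref{thm:main-intro}.

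\begin{theorem}\label{thm:main}
Fix $k,D\in\N$ and $\eps>0$. There is a deterministic polynomial-time algorithm which receives a $(k,D)$-stoquastic Hamiltonian $H$ with $m$ rational terms, together with a witness of polynomial length, and either rejects or outputs a rational number $\hat E$. It has the following properties.
\begin{enumerate}
\item[(i)] Whenever it outputs a number, $\hat E\ge E(H)-3\eps m/8$.
\item[(ii)] For some witness it outputs a number $\hat E\le E(H)+3\eps m/8$.
\end{enumerate}
In particular, $\Stoq(k,D,\eps)\in\NP$.
\end{theorem}

\begin{proof}
Decreasing $\eps$ only strengthens the statement, so we may assume that $\eps\le1$ is rational. Let $\eps_1=2^{-k-3}\eps$. Theorem \ref{thm:sim} with accuracy $\eps_1$ provides constants $K,M$ and a $K$-simple potential $U$ on $\T^N$ such that
\[
|M\lambda(U)-E(H)|\le\eps_1N\le\eps m/8 .
\]
Take $\beta,\sigma,r$ from Theorem \ref{thm:cert} for this $K$ and for the accuracy $\eps_1/M$. All these constants depend only on $k,D,\eps$.

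The algorithm computes $U$ and rejects unless the witness is a rational certificate. Otherwise it uses Lemma \ref{lem:verify} to compute a number $\hat\cC$ within $\eps_1N/M$ of the cost, and outputs $\hat E=M\hat\cC$. The simulation, Theorem \ref{thm:cert} and the evaluation of the cost each contribute an error of at most $\eps_1N\le\eps m/8$. Thus (i) and (ii) follow from the two parts of Theorem \ref{thm:cert}.

Finally, let the verifier accept if the algorithm outputs a number $\hat E\le E_*+\eps m/2$. If $E(H)\le E_*$, some witness is accepted by (ii). If $E(H)\ge E_*+\eps m$, no witness is accepted by (i).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAV} D. Aharonov, I. Arad and T. Vidick, {\it The quantum PCP conjecture}, ACM SIGACT News 44 (2013), no. 2, 47--79.

\bibitem{AG} D. Aharonov and A. B. Grilo, {\it Stoquastic PCP vs.\ randomness}, Proc. 60th IEEE Symposium on Foundations of Computer Science (2019), 1000--1023.

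\bibitem{AGL} D. Aharonov, A. B. Grilo and Y. Liu, {\it StoqMA vs.\ MA: the power of error reduction}, arXiv:2010.02835.

\bibitem{ABN} A. Anshu, N. P. Breuckmann and C. Nirkhe, {\it NLTS Hamiltonians from good quantum codes}, Proc. 55th ACM Symposium on Theory of Computing (2023), 1090--1096.

\bibitem{ADFJM} D. N. Arnold, G. David, M. Filoche, D. Jerison and S. Mayboroda, {\it Localization of eigenfunctions via an effective potential}, Comm. Partial Differential Equations 44 (2019), 1186--1216.

\bibitem{ALMSS} S. Arora, C. Lund, R. Motwani, M. Sudan and M. Szegedy, {\it Proof verification and the hardness of approximation problems}, J. ACM 45 (1998), 501--555.

\bibitem{BLG} S. Balasubramanian, Y. Liao and V. Galitski, {\it Many-body localization landscape}, Phys. Rev. B 101 (2020), 014201.

\bibitem{BaBT} N. Bansal, S. Bravyi and B. M. Terhal, {\it Classical approximation schemes for the ground-state energy of quantum and classical Ising spin Hamiltonians on planar graphs}, Quantum Inf. Comput. 9 (2009), 701--720.

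\bibitem{Be} P. Bernard, {\it Existence of $C^{1,1}$ critical sub-solutions of the Hamilton--Jacobi equation on compact manifolds}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007), 445--452.

\bibitem{BGL} S. G. Bobkov, I. Gentil and M. Ledoux, {\it Hypercontractivity of Hamilton--Jacobi equations}, J. Math. Pures Appl. 80 (2001), 669--696.

\bibitem{BrH} F. G. S. L. Brand\~ao and A. W. Harrow, {\it Product-state approximations to quantum states}, Comm. Math. Phys. 342 (2016), 47--80.

\bibitem{Br} S. Bravyi, {\it Monte Carlo simulation of stoquastic Hamiltonians}, Quantum Inf. Comput. 15 (2015), 1122--1140.

\bibitem{BBT} S. Bravyi, A. J. Bessen and B. M. Terhal, {\it Merlin--Arthur games and stoquastic complexity}, arXiv:quant-ph/0611021.

\bibitem{BDLT} S. Bravyi, D. P. DiVincenzo, D. Loss and B. M. Terhal, {\it Quantum simulation of many-body Hamiltonians using perturbation theory with bounded-strength interactions}, Phys. Rev. Lett. 101 (2008), 070503.

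\bibitem{BDOT} S. Bravyi, D. P. DiVincenzo, R. I. Oliveira and B. M. Terhal, {\it The complexity of stoquastic local Hamiltonian problems}, Quantum Inf. Comput. 8 (2008), 361--385.

\bibitem{BH} S. Bravyi and M. Hastings, {\it On complexity of the quantum Ising model}, Comm. Math. Phys. 349 (2017), 1--45.

\bibitem{BT} S. Bravyi and B. M. Terhal, {\it Complexity of stoquastic frustration-free Hamiltonians}, SIAM J. Comput. 39 (2009), 1462--1485.

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, {\it User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992), 1--67.

\bibitem{DS} A. De and R. A. Servedio, {\it Efficient deterministic approximate counting for low-degree polynomial threshold functions}, Proc. 46th ACM Symposium on Theory of Computing (2014), 832--841.

\bibitem{Ev} L. C. Evans, {\it Partial Differential Equations}, 2nd ed., American Mathematical Society, Providence, 2010.

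\bibitem{FM} M. Filoche and S. Mayboroda, {\it Universal mechanism for Anderson and weak localization}, Proc. Natl. Acad. Sci. USA 109 (2012), 14761--14766.

\bibitem{FMT} M. Filoche, S. Mayboroda and T. Tao, {\it The effective potential of an $M$-matrix}, J. Math. Phys. 62 (2021), 041902.

\bibitem{GJW} D. Gamarnik, A. Jagannath and A. S. Wein, {\it Low-degree hardness of random optimization problems}, Proc. 61st IEEE Symposium on Foundations of Computer Science (2020), 131--140.

\bibitem{Ho} C. J. Holland, {\it A new energy characterization of the smallest eigenvalue of the Schr\"odinger equation}, Comm. Pure Appl. Math. 30 (1977), 755--765.

\bibitem{Ka} D. M. Kane, {\it A small PRG for polynomial threshold functions of Gaussians}, Proc. 52nd IEEE Symposium on Foundations of Computer Science (2011), 257--266.

\bibitem{KSV} A. Yu. Kitaev, A. H. Shen and M. N. Vyalyi, {\it Classical and Quantum Computation}, American Mathematical Society, Providence, 2002.

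\bibitem{LL} J.-M. Lasry and P.-L. Lions, {\it A remark on regularization in Hilbert spaces}, Israel J. Math. 55 (1986), 257--266.

\bibitem{MV} P. B. Miltersen and N. V. Vinodchandran, {\it Derandomizing Arthur--Merlin games using hitting sets}, Comput. Complexity 14 (2005), 256--279.

\bibitem{PY} C. H. Papadimitriou and M. Yannakakis, {\it Optimization, approximation, and complexity classes}, J. Comput. System Sci. 43 (1991), 425--440.

\bibitem{WZ} W. Wang and S. Zhang, {\it The exponential decay of eigenfunctions for tight binding Hamiltonians via landscape and dual landscape functions}, arXiv:2003.07987.

\bibitem{ZLLW} Y. Zheng, J. Leng, Y. Liu and X. Wu, {\it On the computational complexity of Schr\"odinger operators}, arXiv:2411.05120.

\end{thebibliography}
\end{document}
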